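\documentclass[a4paper]{article}

\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Trig}{\mathcal{T}}
\newcommand{\Op}{\mathcal{D}}
\newcommand{\qd}{\mathsf{D}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}

\title{Characterizing flexibility through convex integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

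\begin{document}
\maketitle

\begin{abstract}
  Gromov's ampleness is a pointwise condition which guarantees that an open
  differential relation is flexible. It is not a necessary condition.
  We find one that is both necessary and sufficient. More precisely, an open
  relation of any order satisfies the parametric, relative and dense
  $h$-principle, with bounds on top order derivatives, if and only if its
  fibers are \emph{quasi-ample}. This happens exactly when each fiber satisfies
  the $h$-principle for periodic solutions, at the level of connected components.
  For relations with constant coefficients the bounds are automatic.
  As an application, we determine the linear differential operators with
  surjective symbol for which Gromov and Eliashberg's theorem on frames holds
  in this form.
\end{abstract}

\section*{Introduction}

\subsection*{The reach of convex integration}

Which open differential relations are flexible on every manifold, including
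closed ones? The classical sufficient condition is Gromov's ampleness
\cite{Gromov73, GromovPDR}. One freezes everything except one pure derivative
of top order, and asks that the convex hull of each component of the resulting
slice be the whole space. Convex integration then turns formal solutions into
genuine ones.

Several weaker sufficient conditions are known. Gromov's convex hull extensions,
developed in \cite[Section~2.4]{GromovPDR} and \cite{Spring}, average in several
directions one after the other. Martínez-Aguinaga and del Pino's ampleness up to
avoidance \cite{MAdP} tolerates some bad slices, provided the construction can be
steered around them. All these conditions are built out of oscillations in one
variable, and none of them comes with a converse. When they fail, we learn
nothing about the relation.

On the other hand, Massot and Theillière showed in \cite{MT} that first order
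holonomic approximation, which looks like a different technique, is an instance
of convex integration. This suggests a general question. Is there a form of
convex integration which accounts for \emph{every} fully flexible open relation?

We answer positively for all relations with constant coefficients. For arbitrary
open relations, we answer positively as soon as flexibility is required to keep
top order derivatives bounded. The condition we obtain is ampleness, with points
of a slice replaced by mean values of oscillating solutions in several variables.

\subsection*{A criterion for flexibility}

Let $X \to M$ be a smooth bundle with $n$-dimensional fibers over a manifold of
dimension $m$, and let $r \geqslant 1$. A chart of $X$ is a fibered
identification of an open subset with $\R^m \times \R^n$. In a chart, the space
of $r$-jets splits as
\[
  J^r = J^{r-1} \times E, \qquad E = \Sym^r(\R^m)^* \otimes \R^n,
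\]
and $j^rf = (j^{r-1}f, D^rf)$. The \emph{fibers} of an open relation
$\Rel \subset J^r$ are the open sets
$\Omega_z = \{A \in E \;|\; (z, A) \in \Rel\}$, for $z$ in $J^{r-1}$.

By a \emph{formal solution} we mean a smooth section of $\Rel$ lying above
$j^{r-1}f$ for some section $f$ of $X$. When $r = 1$ this is any section of
$\Rel$. In a chart it is a pair $(f, \varphi)$, with $\varphi$ taking values in
$E$. Its \emph{defect} is $D^rf - \varphi$, and it is holonomic where the defect
vanishes. All families will be smooth, and parametrized by compact manifolds,
possibly with corners.

\begin{definition}
  \label{def:h}
  The relation $\Rel$ satisfies the \emph{$h$-principle} if the following holds.
  Let $F$ be a family of formal solutions parametrized by $P$, which is
  holonomic near a closed set $Z \subset P \times M$. Let
  $\mathcal{U} \subset P \times J^{r-1}$ be a neighborhood of its family of
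  $(r-1)$-jets. Then $F$ is homotopic to a holonomic family, through families of
  formal solutions which agree with $F$ near $Z$ and whose $(r-1)$-jets stay in
  $\mathcal{U}$.

  It satisfies the $h$-principle \emph{with bounds} if in addition, in each
  chart, for every compact $K \subset \Rel$ and every $L > 0$, there is a compact
  $K' \subset \Rel$ with the following property. If $F$ is defined over a closed
  cube, takes values in $K$ and has defect at most $L$ then, whatever $Z$ and
  $\mathcal{U}$ are, such a homotopy exists over this cube with values in $K'$.
\end{definition}

The second part records a familiar feature of convex integration: one improves
the approximation by raising a frequency, and this does not enlarge the set
visited by top order derivatives.

A trigonometric polynomial $u : \R^m \to \R^n$ is a finite sum of terms
$\operatorname{Re}(c_\mu e^{i\mu \cdot y})$, where the frequencies $\mu$ are
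arbitrary real covectors. The principal subspace through $A \in E$ along a
non-zero covector $\xi$ is $A + \xi^r \otimes \R^n$.

\begin{definition}
  \label{def:qa}
  Let $\Omega$ be an open subset of $E$. A \emph{wave} in $\Omega$ is a pair
  $(A, u)$, where $A$ is in $E$ and $u$ is a trigonometric polynomial, such that
  $A + D^ru$ takes its values in a compact subset of $\Omega$. We call $A$ the
  \emph{mean} of the wave. A path of waves is a continuous path using finitely
  many frequencies altogether.

  Let $S$ be the principal subspace along $\xi$ through some $A \in \Omega$. A
  point $B$ of $S$ is \emph{reachable} from $A$ if some path of waves, with all
  its means in $S$, goes from $(A, 0)$ to a wave with mean $B$. We say $\Omega$ is
  \emph{quasi-ample along $\xi$} if, for every $A$ in $\Omega$, the convex hull
  of the reachable points is $S$. It is \emph{quasi-ample} if this holds for
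  every $\xi$.
\end{definition}

Allowing only $u = 0$ in this definition gives back ampleness. We set
$\T^m = \R^m/\Z^m$.

\begin{mainthm}
  For every open relation $\Rel \subset J^r$, the following conditions are
  equivalent.
  \begin{enumerate}
    \item The relation $\Rel$ satisfies the $h$-principle with bounds.

    \item For every fiber $\Omega$ of $\Rel$ and every $A$ in $E$, the map
    \[
      \big\{u \in C^\infty(\T^m, \R^n) \;\big|\; A + D^ru \in \Omega
      \text{ everywhere}\big\} \longrightarrow C^\infty(\T^m, \Omega),
      \qquad u \longmapsto A + D^ru
    \]
    induces a bijection on path components.

    \item Every fiber of $\Rel$ is quasi-ample.
  \end{enumerate}
  In addition, an open subset of $E$ is quasi-ample as soon as it is quasi-ample
  along a set of covectors whose $r$-th powers span $\Sym^r(\R^m)^*$.
\end{mainthm}

The second condition involves one manifold, one parameter, no boundary condition
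and no approximation. It nevertheless implies every other flavor of the
$h$-principle. When coefficients are constant, bounds disappear from the
statement. We call two subsets of $E$ isomorphic if they differ by a translation
and the action of $\GL_m \times \GL_n$.

\begin{cor}
  \label{cor:constant}
  For every open set $\Omega \subset E$, the following conditions are equivalent.
  \begin{enumerate}
    \item[(a)] The relation $D^rf \in \Omega$ satisfies the relative
      $h$-principle on open cubes, with at most one parameter and without any
      approximation requirement.
    \item[(b)] The set $\Omega$ is quasi-ample.
    \item[(c)] On every manifold, every open relation whose non-empty fibers are
      isomorphic to $\Omega$ satisfies the $h$-principle.
  \end{enumerate}
  If $\Omega$ is invariant under multiplication by positive numbers, they are
  also equivalent to:
  \begin{enumerate}
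    \item[(d)] For every $A$ in $\Omega$, there is a path $(c_t, u_t)$ in
      $\R \times C^\infty(\T^m, \R^n)$ such that $c_tA + D^ru_t \in \Omega$
      everywhere, $(c_0, u_0) = (1, 0)$ and $c_1 = 0$.
  \end{enumerate}
\end{cor}

For instance, consider immersions into $\R^n$ whose tangent planes lie in a given
open set of oriented $m$-planes. They satisfy the $h$-principle on all oriented
manifolds if and only if each allowed plane $A$ can be rolled up into a torus
through allowed immersions $x \mapsto c_tAx + u_t(x)$.

Our application concerns a linear differential operator $\Op$ of order $r$, from
sections of a vector bundle $V$ to sections of a vector bundle $W$ of rank $k$.
Let $\sigma_x(\xi) : V_x \to W_x$ be its symbol. For a subspace
$\Pi \subset T_x^*M$, let $W(\Pi)$ be the sum of the images of $\sigma_x(\xi)$
for $\xi$ in $\Pi$. We assume the symbol is surjective, meaning that
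$W(T^*_xM) = W_x$ for all $x$. The \emph{frame relation} of $\Op$ asks for
sections $s_1, \dots, s_k$ of $V$ such that $\Op s_1, \dots, \Op s_k$ are
everywhere independent. A theorem of Gromov and Eliashberg gives flexibility for
symbols of rank at least two, see \cite[Chapter~20]{EM}. It produces for instance
framings by divergence free vector fields in dimension at least three. Some
assumption is needed, since exact $1$-forms never frame a closed manifold.

\begin{theorem}
  \label{thm:frames}
  The frame relation of $\Op$ satisfies the $h$-principle with bounds if and only
  if every $T^*_xM$ contains a line or a plane $\Pi$ such that
  $\dim W(\Pi) > \dim \Pi$. This always holds when $k > m$. When it holds and $M$
  is closed, $\Op$ induces a weak homotopy equivalence from the space of
  solutions to the space of frames of $W$.
\end{theorem}

Lines give the classical case and planes give the new one. An example is the
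operator $i\partial\bar\partial$ on a complex manifold of dimension
$d \geqslant 2$, with $\Pi = \Span(dx_1, dx_2)$, where $x_j = \operatorname{Re} z_j$.
Hence every frame of the bundle of real $(1,1)$-forms is homotopic to the Levi
forms of $d^2$ functions.

Several earlier ideas are used here. Our loops follow Gromov's construction, and
we use them in a formula without integration, as Theillière does in
\cite{Theilliere}. The step from ample to quasi-ample sets is modeled on the step
from rank one convexity to Morrey's quasiconvexity \cite{Morrey}. The reduction of
all flavors of flexibility to a simple test is in the spirit of Forstnerič's
characterization of Oka manifolds \cite{Forstneric}.

The criterion has two limitations. First, with variable coefficients, the bounds
cannot be dropped. Curves transverse to a contact structure are flexible
\cite[Section~14.2]{EM}, although each fiber is a union of two half-spaces. Such
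flexibility comes from the way fibers vary, and we do not characterize it.
Second, we give no bound on the number of frequencies, so quasi-ampleness can be
much harder to check than ampleness.

\subsection*{The three Hessians example}

The simplest new case of Theorem~\ref{thm:frames} shows what waves can do. Take
$m = r = 2$ and $n = 3$, and ask for maps $f : \R^2 \to \R^3$ such that
\[
  \det(f_{xx}, f_{yy}, f_{xy}) \neq 0.
\]
This determinant is affine on each principal subspace, so every component of
every slice is convex. Averaging loops, however many times, never leaves the
relation.

However, Ball, Currie and Olver observed in \cite{BCO} that this determinant is
not a null Lagrangian. Three frequencies adding up to zero can change its
average, a mechanism which also underlies Šverák's example \cite{Sverak}. We need
more than this, since the gain has to be positive at every point. In
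Section~\ref{sub:crossing} we find trigonometric correction terms such that
\begin{align*}
  f_1 &= x^2/2 + \epsilon\cos(3x + 2y) + O(\epsilon^2), \\
  f_2 &= y^2/2 - \epsilon\cos(2x + 2y) + O(\epsilon^2), \\
  f_3 &= t\,xy - \cos x - \cos y + O(\epsilon)
\end{align*}
has determinant $t(1 + O(\epsilon)) + 2\epsilon^2 + O(\epsilon^3)$. The
determinant of the mean is $t$. So we can fix a small $\epsilon$ and lower $t$
from $1$ to a negative value. The mean crosses the forbidden hypersurface while
the wave never touches it.

\paragraph{Outline}

Section~\ref{sec:waves} collects elementary facts about waves.
Section~\ref{sec:criterion} proves the main theorem and its corollary.
Sufficiency is proved in Sections~\ref{sub:loops} and~\ref{sub:corrugation}, and
necessity in Section~\ref{sub:torus}. Section~\ref{sec:frames} proves
Theorem~\ref{thm:frames}. No previous $h$-principle is used in the proofs.

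\section{Waves and quasi-ample sets}
\label{sec:waves}

A change of chart acts on a fiber of $J^r \to J^{r-1}$ by a translation and an
element of $\GL_m \times \GL_n$. These transformations preserve waves and
principal subspaces, because frequencies are not confined to a lattice. So
quasi-ampleness of a fiber does not depend on the chart.

Given a finite set $\Xi$ of covectors, let $\Trig_\Xi$ be the finite dimensional
space of trigonometric polynomials with frequencies in $\Xi$.

\begin{lemma}
  \label{lem:open}
  Let $\Rel$ be an open relation in a chart. The set of
  $(z, A, u) \in J^{r-1} \times E \times \Trig_\Xi$ such that $(A, u)$ is a wave
  in $\Omega_z$ is open. If $(z, A, u)$ ranges over a compact subset of it and
  $y$ ranges over $\R^m$, then $(z, A + D^ru(y))$ stays in a compact subset of
  $\Rel$.
\end{lemma}

\begin{proof}
  Let $\Theta$ be the closure of the image of
  $y \mapsto (e^{i\mu \cdot y})_{\mu \in \Xi}$. It is compact, and
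  $(z, A + D^ru(y))$ extends to a continuous function of $(z, A, u)$ and a point
  of $\Theta$. The pair $(A, u)$ is a wave in $\Omega_z$ exactly when this
  function sends $\{(z, A, u)\} \times \Theta$ into $\Rel$. Both claims follow.
\end{proof}

Smooth periodic solutions are as good as waves.

\begin{lemma}
  \label{lem:fejer}
  Let $(A_t, u_t)$ be a continuous path in $E \times C^\infty(\T^m, \R^n)$ such
  that $u_0 = 0$ and $A_t + D^ru_t$ takes values in an open set $\Omega$. Then
  there is a path of waves in $\Omega$ which starts at $(A_0, 0)$ and has means
  $A_t$.
\end{lemma}

\begin{proof}
  The Fejér operators are uniformly bounded on $C^r(\T^m, \R^n)$ and converge
  pointwise to the identity. So they converge uniformly on the compact set
  $\{u_t\}$, and we can replace $u_t$ by its Fejér mean of some fixed large
  order.
\end{proof}

\section{The criterion}
\label{sec:criterion}

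\subsection{Loops of waves}
\label{sub:loops}

The obstacle to using waves in convex integration is that they cannot be
superposed. Waves chosen at nearby jets may be unrelated, and each of them fills
the whole space. We will confine them to disjoint parallel slabs, by running
through paths of waves in the transverse direction. The first lemma builds the
content of one slab.

\begin{lemma}
  \label{lem:slab}
  Let $O$ be a connected open neighborhood of $0$ in a finite dimensional vector
  space, and let $\pi$ be a linear map from this space to $\R^n$. Let $0 < l < 1$
  and $\delta > 0$, and assume $a/l$ is in the convex hull of $\pi(O)$. Then
  there is a smooth family of maps $\gamma_\tau : \R \to O$, for $\tau$ in
  $[0, 1]$, supported in $(0, l)$, such that $\gamma_0 = 0$ and
  \[
    \Big\|\int \pi \circ \gamma_\tau - \tau a\Big\| < \delta
    \quad\text{for all } \tau.
  \]
\end{lemma}

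\begin{proof}
  Write $a/l$ as a convex combination of the images of finitely many points of
  $O$. Choose a smooth path $\omega : [0, 1] \to O$ which starts at $0$ and waits
  at each of these points for a time close to its weight. We can ensure that the
  mean of $\pi \circ \omega$ is at distance less than $\delta$ from $a/l$.

  This mean does not change if we precompose with the tent map
  $s \mapsto 1 - |2s - 1|$. Let $\theta : [0, 1] \to [0, 1]$ be a smooth
  approximation of the tent map which vanishes near both ends, and set
  $\omega_\rho(s) = \omega(\rho\,\theta(s))$ for $\rho$ in $[0, 1]$. These loops
  vanish near both ends, $\omega_0 = 0$, and we can assume the mean $\bar a$ of
  $\pi \circ \omega_1$ still satisfies $\|\bar a - a/l\| < \delta$.

  Let $\psi : \R \to [0, 1]$ be smooth, equal to $0$ on $(-\infty, 0]$ and to $1$
  on $[1, \infty)$. Cut $[0, l]$ into $\nu$ equal intervals. On the $j$-th one,
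  let $\gamma_\tau$ be the loop $\omega_{\psi(\nu\tau - j + 1)}$, affinely
  reparametrized. The first $\lfloor \nu\tau \rfloor$ intervals carry $\omega_1$
  and at most one other carries a non-zero loop. Hence
  $\int \pi \circ \gamma_\tau = \tau l \bar a + O(1/\nu)$ uniformly in $\tau$.
  Since $l < 1$, any large $\nu$ is suitable.
\end{proof}

We now build loops depending on a jet, rather than on a point of the source. This
is what will give the bounds. We work in a chart and set $\mathbb{S}^1 = \R/\Z$.

\begin{lemma}
  \label{lem:profile}
  Assume all fibers of the open relation $\Rel$ are quasi-ample along $\xi$. Let
  $K \subset \Rel$ be compact and let $L > 0$. There are a finite set $\Xi$ and a
  smooth map
  \[
    (b, u) : (J^r \times \R^n) \times \mathbb{S}^1 \to \R^n \times \Trig_\Xi
  \]
  such that, for every $\alpha = (z, A, a)$ in $J^r \times \R^n$:
  \begin{enumerate}
    \item[(i)] the mean of $b(\alpha, \cdot)$ is $a$;
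    \item[(ii)] if $a = 0$ then $b(\alpha, \cdot)$ and $u(\alpha, \cdot)$ vanish;
    \item[(iii)] if $(z, A) \in K$ and $\|a\| \leqslant L$ then
      $\big(A + \xi^r \otimes b(\alpha, s),\, u(\alpha, s)\big)$ is a wave in
      $\Omega_z$ for all $s$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We identify $J^r \times \R^n$ with $\R^d$ and set $c = 2^d$. Cut
  $\mathbb{S}^1$ into arcs $I_0, \dots, I_c$ of length $l = 1/(c+1)$. Let $\beta$
  be a smooth function with integral $1$, supported in the interior of $I_0$.
  Choose $\delta > 0$ such that
  \begin{equation}
    \label{eq:margin}
    \big(z, A + \beta(s)\, \xi^r \otimes e\big) \in \Rel
    \quad\text{whenever } (z, A) \in K,\ s \in \mathbb{S}^1,\
    \|e\| \leqslant (c+1)\delta.
  \end{equation}
  Let $C$ be the compact set
  $K \times \{\delta \leqslant \|a\| \leqslant L\}$.

  Fix $\alpha_0 = (z_0, A_0, a_0)$ in $C$. Consider the set of
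  $(b, u) \in \R^n \times \Trig_\Xi$ such that $(A_0 + \xi^r \otimes b, u)$ is a
  wave in $\Omega_{z_0}$. It is open by Lemma~\ref{lem:open}. Let $O$ be the
  component of $0$ and let $\pi(b, u) = b$. By quasi-ampleness, $a_0/l$ is in the
  convex hull of $\pi(O)$ for a suitable finite $\Xi$. So Lemma~\ref{lem:slab}
  gives a family $\gamma_\tau$, whose image is compact. By Lemma~\ref{lem:open},
  $\alpha_0$ has a neighborhood $U(\alpha_0)$ such that, for $(z, A, a)$ in it,
  $\|a - a_0\| < \delta$ and $(A + \xi^r \otimes b, u)$ is a wave in $\Omega_z$
  for all $(b, u)$ in this image. Note that $a \neq 0$ on $U(\alpha_0)$.

  We cover $\R^d$ by the open cubes $\eta\big(p + (-1, 1)^d\big)$ with
  $p \in \Z^d$, and color them by the class of $p$ modulo $2$. There are $c$
  colors, which we number from $1$ to $c$, and cubes of the same color are
  disjoint. Let $U_j$ be the finitely many cubes meeting $C$. For small $\eta$,
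  each $U_j$ lies in some $U(\alpha_j)$, with $\alpha_j = (z_j, A_j, a_j)$. Let
  $\gamma^j_\tau$ be the corresponding family, translated into the arc numbered
  by the color of $U_j$, and let $\Xi$ now contain all frequencies involved.

  Choose smooth functions $\lambda_j \geqslant 0$ supported in $U_j$, whose sum
  is at most $1$ everywhere and equals $1$ on $C$. We set
  \[
    e(\alpha) = a - \sum_j \int \pi \circ \gamma^j_{\lambda_j(\alpha)}, \qquad
    (b, u)(\alpha, s) = \big(\beta(s)e(\alpha), 0\big)
      + \sum_j \gamma^j_{\lambda_j(\alpha)}(s).
  \]
  Property (i) holds by definition of $e$. If $a = 0$ then all $\lambda_j(\alpha)$
  vanish, and (ii) follows.

  Let $\alpha$ be as in (iii). At most one cube of each color contains $\alpha$.
  So the sum has at most $c$ non-zero terms, and they are supported in different
  arcs. This proves (iii) for $s$ outside $I_0$. Either
  $\sum \lambda_j(\alpha) = 1$ or $\|a\| < \delta$, hence
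  \[
    \|e(\alpha)\| \leqslant \Big(1 - \sum_j \lambda_j(\alpha)\Big)\|a\|
      + \sum_j \lambda_j(\alpha)\|a - a_j\| + c\,\delta \leqslant (c + 1)\delta.
  \]
  So \eqref{eq:margin} proves (iii) for $s$ in $I_0$.
\end{proof}

\subsection{Corrugation at two scales}
\label{sub:corrugation}

The next proposition says that any bounded change of top order derivatives can be
compensated by a small function.

\begin{proposition}
  \label{prop:corrugation}
  Let $\Rel$ be an open relation in a chart. Assume its fibers are quasi-ample
  along covectors $\xi_1, \dots, \xi_\nu$ whose $r$-th powers form a basis of
  $\Sym^r(\R^m)^*$. For every compact $K \subset \Rel$ and every $L > 0$, there
  is a compact $K' \subset \Rel$ with the following property.

  Let $Q$ be a closed cube, $P$ a parameter space and $\epsilon > 0$. Let
  $(z, \varphi) : P \times Q \to K$ and $G : P \times Q \to E$ be smooth maps,
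  with $\|G\| \leqslant L$. Then there is a smooth map $h : P \times Q \to \R^n$,
  vanishing wherever $G$ does, such that $\|h\|_{C^{r-1}} < \epsilon$ and
  \[
    \big(z + j^{r-1}h,\; \varphi + G + D^rh\big) \in K'
    \quad\text{on } P \times Q.
  \]
\end{proposition}

Here all derivatives are taken along $Q$, and adding $j^{r-1}h$ does not move the
base point in $\R^m$.

\begin{proof}
  Write $G = \sum_i \xi_i^r \otimes a_i$. The $a_i$ are bounded in terms of $L$
  and vanish wherever $G$ does. We can treat the terms one after the other, the
  compact set $K'$ of each step being the compact set $K$ of the next one. So we
  assume $G = \xi^r \otimes a$ with $\|a\| \leqslant L$.

  Let $(b, u)$ be given by Lemma~\ref{lem:profile}. By Lemma~\ref{lem:open}, all
  the points
  \begin{equation}
    \label{eq:model}
    \big(z,\; A + \xi^r \otimes b(\alpha, s) + D^r_y u(\alpha, s)(y)\big),
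  \end{equation}
  with $\alpha$ as in (iii), $s \in \mathbb{S}^1$ and $y \in \R^m$, lie in a
  compact subset of $\Rel$. Let $K'$ be a compact neighborhood of this subset in
  $\Rel$. It does not depend on $P$, $Q$, $\epsilon$ or the given maps.

  By (i), $b(\alpha, \cdot) - a$ has mean zero. Taking $r$ times the primitive
  with mean zero gives a smooth $B(\alpha, s)$, periodic in $s$, such that
  $\partial_s^r B = b - a$. We now let $\alpha = (z, \varphi, a)$ depend on
  $(p, x)$ and set $h = h_1 + h_2$, where
  \[
    h_1(p, x) = \frac1{N_1^r}\, B\big(\alpha(p, x), N_1\, \xi \cdot x\big), \qquad
    h_2(p, x) = \frac1{N_2^r}\, u\big(\alpha(p, x), N_1\, \xi \cdot x\big)(N_2x).
  \]
  By (ii), $h$ vanishes wherever $a$ does. Derivatives of $h_1$ of order less than
  $r$ are $O(1/N_1)$ and
  \[
    D^rh_1 = \xi^r \otimes \big(b(\alpha, N_1\,\xi \cdot x) - a\big) + O(1/N_1).
  \]
  We fix a large $N_1$. The coefficients of the trigonometric polynomial
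  $u(\alpha, N_1\, \xi \cdot x)$ are then fixed smooth functions on the compact
  set $P \times Q$. Hence derivatives of $h_2$ of order less than $r$ are
  $O(1/N_2)$ and
  \[
    D^rh_2 = D^r_y u(\alpha, N_1\, \xi \cdot x)(N_2x) + O(1/N_2).
  \]
  So, taking $N_1$ and then $N_2$ large, we make $h$ as small as we like in
  $C^{r-1}$, and $(z + j^{r-1}h, \varphi + G + D^rh)$ as close as we like to
  points of the form \eqref{eq:model}.
\end{proof}

\begin{proposition}
  \label{prop:sufficient}
  Under the assumptions of Proposition~\ref{prop:corrugation}, the condition over
  cubes from Definition~\ref{def:h} holds in the given chart. An open relation
  whose fibers are quasi-ample satisfies the $h$-principle with bounds.
\end{proposition}

\begin{proof}
  Let $(f, \varphi)$ be a family of formal solutions over a cube $Q$, and let
  $\chi : P \times Q \to [0, 1]$ be smooth. We apply
  Proposition~\ref{prop:corrugation} with an extra parameter $t \in [0, 1]$,
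  with $z = j^{r-1}f$ and with $G^t = t\chi\,(D^rf - \varphi)$. We get formal
  solutions
  \begin{equation}
    \label{eq:homotopy}
    f^t = f + h^t, \qquad \varphi^t = \varphi + G^t + D^rh^t
  \end{equation}
  with values in $K'$, where $f^t$ is arbitrarily $C^{r-1}$-close to $f$. Their
  defect is
  \[
    D^rf^t - \varphi^t = (1 - t\chi)(D^rf - \varphi).
  \]
  This homotopy starts at $(f, \varphi)$. It is constant on every open set where
  either $\chi$ or the initial defect vanishes. Taking $\chi = 1$ proves the first
  claim.

  Now let $F$ be a family over $M$, with underlying sections $f$. Choose a locally
  finite collection of compact sets $P_i \times Q_i$, where $Q_i$ is a cube in a
  chart of $X$ containing $f(P_i \times Q_i)$. Choose them together with functions
  $\chi_i$, supported in their interiors, such that the sets $\{\chi_i = 1\}$
  cover $P \times M$. After shrinking $\mathcal{U}$, every family whose
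  $(r-1)$-jets are in $\mathcal{U}$ also sends $P_i \times Q_i$ into the $i$-th
  chart.

  We apply \eqref{eq:homotopy} with $\chi_1, \chi_2, \dots$ in turn, always
  staying in $\mathcal{U}$. Nothing changes on the interior of the initial
  holonomic locus. The $i$-th step multiplies the defect by $1 - \chi_i$, so the
  final family is holonomic. Each compact set is affected by finitely many steps,
  so the steps can be concatenated into a smooth homotopy.
\end{proof}

\subsection{The torus test}
\label{sub:torus}

We turn to the converse. Let us say an open set $\Omega \subset E$ is
\emph{flexible on cubes} if the following holds when $P$ is a point or an
interval. Every family of formal solutions of $D^rf \in \Omega$ over a closed
cube, holonomic near a closed set $Z$, is homotopic to a holonomic family over
the interior of the cube, by a homotopy which is constant near $Z$. For this
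relation, a formal solution is just a pair $(g, \varphi)$ where $\varphi$ takes
values in $\Omega$ and $g$ is arbitrary.

The first step freezes coefficients. It is the only one that uses bounds.

\begin{lemma}
  \label{lem:freeze}
  If the condition over cubes from Definition~\ref{def:h} holds for an open
  relation $\Rel$ in some chart, then every fiber of $\Rel$ in this chart is
  flexible on cubes.
\end{lemma}

\begin{proof}
  Fix $z_0$ in $J^{r-1}$. We may assume it lies above the origin, and we write it
  as the jet of a polynomial $f_0$ of degree less than $r$. Let $(g, \varphi)$ be
  a family of formal solutions of $D^rf \in \Omega_{z_0}$ over a cube $Q$. For
  $\rho > 0$ we define, on $\rho Q$,
  \[
    f_\rho(x) = f_0(x) + \rho^r g(x/\rho), \qquad
    \varphi_\rho(x) = \varphi(x/\rho).
  \]
  The defect of $(f_\rho, \varphi_\rho)$ at $x$ is the defect of $(g, \varphi)$ at
  $x/\rho$, so it has a bound $L$ independent of $\rho$. Let $K$ be the product of
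  a closed ball around $z_0$ with the image of $\varphi$, the ball being so small
  that $K \subset \Rel$. As $\rho$ goes to zero, $j^{r-1}f_\rho$ converges
  uniformly to $z_0$. So the rescaled families take values in $K$ for small
  $\rho$.

  Let $K'$ be associated to $K$ and $L$. There is a neighborhood $U$ of $z_0$ such
  that $A \in \Omega_{z_0}$ whenever $(z, A) \in K'$ and $z \in U$. Indeed, the
  set of $(z, A) \in K'$ with $A \notin \Omega_{z_0}$ is compact, and its
  projection to $J^{r-1}$ misses $z_0$.

  We now choose $\rho$ so small that $j^{r-1}f_\rho$ lies in the interior of $U$.
  The assumption gives a relative homotopy $(f^t, \varphi^t)$ to a holonomic
  family, with values in $K'$ and with $(r-1)$-jets in $U$. So $\varphi^t$ takes
  values in $\Omega_{z_0}$. Undoing the rescaling gives the required homotopy.
\end{proof}

\begin{lemma}
  \label{lem:torus}
  If $\Omega$ is flexible on cubes then it satisfies the second condition of the
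  main theorem.
\end{lemma}

\begin{proof}
  Fix $A$ in $E$. We consider pairs $(u, \varphi)$ of smooth maps from $\T^m$ to
  $\R^n$ and to $\Omega$, and call them holonomic where $\varphi = A + D^ru$. It is
  enough to prove that a family of pairs, parametrized by a point or an interval
  and holonomic near $\partial P \times \T^m$, can be made holonomic by a homotopy
  relative to $\partial P$. The case of a point gives surjectivity on components.
  The case of an interval gives injectivity, since a path of maps $\varphi$ can
  be made smooth and stationary near its ends, and $u$ can be interpolated
  linearly.

  Cover $\T^m$ by finitely many closed cubes $Q'_i$, each in the interior of an
  embedded closed cube $Q_i$. Assume the family is already holonomic near
  \[
    Z = (\partial P \times \T^m) \cup \big(P \times (Q'_1 \cup \dots \cup Q'_{i-1})\big).
  \]
  Over $Q_i$, we add to $u$ a polynomial whose $r$-th derivative is $A$, and use
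  flexibility on cubes. This gives a homotopy $(u^t, \varphi^t)$ over the interior
  of $Q_i$, constant near $Z$ and ending at a holonomic family. Let $\chi$ be a
  cut-off function supported in this interior and equal to $1$ near $Q'_i$.
  Replacing $t$ by $t\chi(x)$ gives a homotopy of pairs on the whole torus, since
  nothing ties $\varphi$ to $u$. It is constant near $Z$, and its end is also
  holonomic near $P \times Q'_i$. We conclude by induction on $i$.
\end{proof}

\begin{lemma}
  \label{lem:lift}
  Assume $\Omega$ satisfies the second condition of the main theorem. For every
  $A \in \Omega$ and $B \in E$, there is a path $(A_t, u_t)$ as in
  Lemma~\ref{lem:fejer} such that $A_t$ goes from $A$ to $B$ within the segment
  $[A, B]$. In particular $\Omega$ is quasi-ample.
\end{lemma}

\begin{proof}
  Let $\mathcal{C}$ be the path component of the constant map $A$ in
  $C^\infty(\T^m, \Omega)$. The set
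  \[
    \mathcal{S} = \big\{(A', u) \in [A, B] \times C^\infty(\T^m, \R^n) \;\big|\;
      A' + D^ru \in \mathcal{C}\big\}
  \]
  is open in $[A, B] \times C^\infty(\T^m, \R^n)$, so its path components are
  open. By assumption, each fiber of $\mathcal{S} \to [A, B]$ is non-empty and
  path connected. So the components of $\mathcal{S}$ project onto disjoint open
  sets which cover the segment. There is therefore only one component, and we can
  join $(A, 0)$ to a point above $B$.

  When $B$ is in a principal subspace through $A$, Lemma~\ref{lem:fejer} shows it
  is reachable from $A$.
\end{proof}

All the pieces are now available.

\begin{proof}[Proof of the main theorem]
  The first condition implies the second by Lemmas~\ref{lem:freeze}
  and~\ref{lem:torus}. The second implies the third by Lemma~\ref{lem:lift}. The
  third implies the first by Proposition~\ref{prop:sufficient}.

  Assume $\Omega$ is quasi-ample along covectors whose $r$-th powers span. We
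  extract a basis and apply the first part of Proposition~\ref{prop:sufficient}
  to the relation $J^{r-1} \times \Omega$. The same three lemmas then show that
  $\Omega$ is quasi-ample.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:constant}]
  Condition (a) makes $\Omega$ flexible on cubes, so it implies (b) by
  Lemmas~\ref{lem:torus} and~\ref{lem:lift}. The main theorem shows that (b)
  implies (c), which contains (a). Also (b) implies (d), by the main theorem and
  Lemma~\ref{lem:lift} with $B = 0$.

  Assume $\Omega$ is a cone satisfying (d), and fix $A \in \Omega$ and $B \in E$.
  Stopping the path at the first zero of $c_t$, we can assume $c_t > 0$ for
  $t < 1$. There is $\delta > 0$ such that $c_tA + D^ru_t + C$ takes values in
  $\Omega$ for all $t$ and all $\|C\| \leqslant \delta$. Choose $t_1 < 1$ such
  that $c_{t_1}\|B - A\| \leqslant \delta$. We follow the path $(A, u_t/c_t)$ up
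  to time $t_1$, and then move the mean from $A$ to $B$ along the segment. This
  stays in $\Omega$, so Lemma~\ref{lem:fejer} gives (b).
\end{proof}

\section{Frames}
\label{sec:frames}

In this section we prove Theorem~\ref{thm:frames}. Its last claim follows from
the $h$-principle. Indeed, sections of $J^r(V^k)$ which are holonomic up to order
$r-1$ form a vector space, which $\Op$ maps linearly to sections of $W^k$. This
map has a continuous linear right inverse since the symbol is surjective. So it
restricts to a homotopy equivalence from formal solutions to frames.

By the main theorem, the other claims are questions at one point $x$, which we
drop from the notation. The symbol is a linear surjection
$\Sigma : E = \Sym^r(\R^m)^* \otimes V^k \to W^k$. Lower order terms only add a
constant, so each fiber above $x$ is a translate of
\[
  \Omega = \{A \in E \;|\; \det \Sigma A \neq 0\}.
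\]
Whether $(A, u)$ is a wave depends only on $u$ and $Y = \Sigma A$, so we will
regard $Y$ as the mean. Moving in a principal subspace along $\xi$ adds to each
vector of $Y$ an arbitrary element of $\im \sigma(\xi)$. Constant invertible
linear changes of the $k$ unknowns preserve the whole situation. They act
transitively on bases of $W$.

\subsection{The ample case and the rigid case}

Assume first that some $\sigma(\xi)$ has rank $\rho \geqslant 2$. Given a basis
$Y$, we change unknowns so that its first $\rho$ vectors span
$\im \sigma(\xi)$. The slice through $Y$ is then the product of $\GL_\rho$ with a
vector space. Each component of $\GL_\rho$ is an open cone, and its convex hull
contains $0$ by averaging over $\mathrm{SO}_\rho$. So this convex hull is the
whole space of matrices, and the slice is ample. Covectors of rank at least two
form a non-empty open set, so their $r$-th powers span, and $\Omega$ is
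quasi-ample.

From now on all $\sigma(\xi)$ have rank at most one. We choose $v \in V$ such that
\[
  q : \xi \mapsto \sigma(\xi)v
\]
is not identically zero. It is a homogeneous polynomial map of degree $r$, and
$\im \sigma(\xi) = \R q(\xi)$ when $q(\xi) \neq 0$. By continuity, $q(\Pi)$ spans
$W(\Pi)$ for every subspace $\Pi$ on which $q$ is not identically zero.

\begin{lemma}
  If $\dim W(\Pi) \leqslant 2$ for every plane $\Pi$, then $k \leqslant m$ and
  $\Omega$ is not quasi-ample.
\end{lemma}

\begin{proof}
  We claim that, for $j \geqslant 2$ and all $v_1, \dots, v_j$ in $V$,
  \begin{equation}
    \label{eq:null}
    \mu_1 + \dots + \mu_j = 0 \quad\Longrightarrow\quad
    \sigma(\mu_1)v_1 \wedge \dots \wedge \sigma(\mu_j)v_j = 0.
  \end{equation}
  This is obvious if $k = 1$. Otherwise $q(\mu)$ and $q(\mu')$ are independent for
  generic $(\mu, \mu')$, and the assumption puts $q(\mu + \mu')$ in their span. By
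  induction, $q(\mu_1 + \dots + \mu_{j-1})$ is in the span of
  $q(\mu_1), \dots, q(\mu_{j-1})$ for generic $\mu_1, \dots, \mu_{j-1}$. This
  proves \eqref{eq:null} generically, hence everywhere.

  A generic set of $m + 1$ covectors can be rescaled to have sum zero. So
  \eqref{eq:null} shows that any $m + 1$ values of $q$ are dependent, and
  $k \leqslant m$.

  Now expand $\det(Y + \Sigma D^ru)$ by multilinearity, for a trigonometric
  polynomial $u$. By \eqref{eq:null}, its average is $\det Y$. Hence no wave has a
  singular mean. If $q(\xi) \neq 0$ then $\det$ is a non-constant affine function
  on the principal subspace along $\xi$ through a basis $Y$. All points reachable
  from $Y$ lie on one side of its zero set.
\end{proof}

\subsection{Crossing the singular hypersurface}
\label{sub:crossing}

The next lemma covers the remaining case of Theorem~\ref{thm:frames}. We perturb a
degenerate configuration which already oscillates in two directions. These
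oscillations ensure that the average is the only obstruction to solving the
linearized equation.

\begin{lemma}
  If $\dim W(\Pi) \geqslant 3$ for some plane $\Pi$, then $\Omega$ is quasi-ample.
\end{lemma}

\begin{proof}
  We first choose frequencies and a basis. We take $v$ so that $q$ is not
  identically zero on $\Pi$. Then $q$ has independent values at three covectors
  of $\Pi$. They are pairwise non-proportional, so after rescaling one is the sum
  of the other two. Hence the polynomial map
  \[
    \Delta(\mu, \mu') = q(\mu) \wedge q(\mu') \wedge q(\mu + \mu')
  \]
  is not identically zero. Avoiding countably many proper algebraic subsets, we
  find independent covectors $\zeta$ and $\zeta'$ such that, setting
  $\eta = 2\zeta + 2\zeta'$,
  \[
    \Delta(\zeta, \eta) \neq 0 \quad\text{and}\quad
    \Delta(j\zeta, j'\zeta') \neq 0 \text{ for all non-zero integers } j, j'.
  \]
  We set $e_1 = q(\zeta)$ and $e_2 = q(\zeta')$. There is a linear form $\ell$ on
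  $W$ which vanishes on $e_1$ and $e_2$, but on no $q(j\zeta + j'\zeta')$ with
  $jj' \neq 0$. The span of $q(\zeta)$, $q(\eta)$ and $q(\zeta + \eta)$ meets
  $\ker \ell$ in a plane. Let $e_3, \dots, e_{k-1}$ be a basis of a common
  complement, in $\ker \ell$, to this plane and to $\Span(e_1, e_2)$. Then
  \begin{equation}
    \label{eq:basis}
    q(\zeta + \eta),\; q(\eta),\; e_3, \dots, e_{k-1},\; q(\zeta)
    \quad\text{is a basis of } W.
  \end{equation}

  Covectors $\xi$ such that $\ell(q(\xi)) \neq 0$ are dense, so it suffices to
  prove quasi-ampleness along each of them. We fix one, and let $e_k$ be the
  multiple of $q(\xi)$ such that $\ell(e_k) = 1$. After a change of unknowns, the
  starting point is $Y_1$, where
  \[
    Y_t = (e_1, \dots, e_{k-1}, te_k).
  \]
  The line of all $Y_t$ lies in the principal subspace along $\xi$. Determinants
  will be computed in the basis $Y_1$. The half-space $\{\det > 0\}$ of this
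  principal subspace is reachable using $u = 0$. So it suffices to reach every
  $Y_t$ with $t < 0$.

  We now set up the linearized problem. Let $\Trig$ be the space of real
  trigonometric polynomials with integer frequencies $(j, j')$ in the variables
  $s = \zeta \cdot y$ and $s' = \zeta' \cdot y$. Let $\Trig_0$ be the subspace
  using only frequencies with $jj' \neq 0$. For $g$ in $\Trig$, let $\qd g$ be the
  $W$-valued function obtained by applying the symbol to $D^r(gv)$, so that
  \[
    \qd \cos(\mu \cdot y + \theta) = q(\mu)\cos(\mu \cdot y + \theta + r\pi/2).
  \]
  By our choice of $\ell$, the operator $\ell\qd$ is a bijection of $\Trig_0$. We
  perturb only the first, second and last unknowns, and consider
  \[
    \Phi_t(g_1, g_2, g_3) =
    \det\big(e_1 + \qd g_1,\; e_2 + \qd g_2,\; e_3, \dots, e_{k-1},\;
      te_k + \qd g_3\big).
  \]
  Choose $w \in \Trig$ such that $\qd w = e_1\cos s + e_2 \cos s'$. Then
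  $\Phi_t(0, 0, \tau w) = t$ for all real $\tau$. The derivative of $\Phi_0$ at
  $(0, 0, w)$ is
  \[
    \Lambda(g_1, g_2, g_3) =
      \ell\qd g_3 - \cos s\; \ell\qd g_1 - \cos s'\; \ell\qd g_2 .
  \]
  Its image contains $\Trig_0 + \cos s\, \Trig_0 + \cos s'\, \Trig_0$. If
  $\psi \in \Trig$ depends only on $s$ and has mean zero, it belongs to this sum
  since
  \[
    \psi = \cos s'\,(2\psi \cos s') - \psi \cos 2s'.
  \]
  The same holds with $s$ and $s'$ exchanged. So the image of $\Lambda$ contains
  every element of $\Trig$ with mean zero.

  Next we find an element $g$ of $\ker \Lambda$ along which the average increases.
  Choose $g_1$ and $g_2$ such that
  \[
    \qd g_1 = \pm\, q(\zeta + \eta)\cos(3s + 2s'), \qquad
    \qd g_2 = q(\eta)\cos(2s + 2s').
  \]
  Both $\cos s\; \ell\qd g_1$ and $\cos s'\; \ell\qd g_2$ are in $\Trig_0$. So
  there is $g_3 \in \Trig_0$ such that $g = (g_1, g_2, g_3)$ is in
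  $\ker \Lambda$. The coefficient of $\epsilon^2$ in
  $\Phi_0\big((0, 0, w) + \epsilon g\big)$ is
  \[
    \Gamma = \det(\qd g_1, \qd g_2, \dots, \qd w)
      + \det(\qd g_1, e_2, \dots, \qd g_3)
      + \det(e_1, \qd g_2, \dots, \qd g_3),
  \]
  where the dots stand for $e_3, \dots, e_{k-1}$. The last two terms have mean
  zero. Indeed only equal or opposite frequencies could contribute, and they give
  proportional columns. In the first term, the part of $\qd w$ involving $\cos s'$
  does not contribute, and $\cos(3s + 2s')\cos(2s + 2s')\cos s$ has mean $1/4$. So
  the mean of $\Gamma$ is
  \[
    \kappa = \pm \tfrac14 \det\big(q(\zeta + \eta), q(\eta), e_3, \dots, e_{k-1},
      q(\zeta)\big).
  \]
  It is non-zero by \eqref{eq:basis}, and we choose the sign which makes it
  positive.

  Let $g'$ solve $\Lambda g' = \kappa - \Gamma$, and set
  $u_\epsilon = (0, 0, w) + \epsilon g + \epsilon^2 g'$. Uniformly in $y$, and
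  with error terms independent of $t$, we have
  \[
    \Phi_t(u_\epsilon) = t\big(1 + O(\epsilon)\big) + \kappa\epsilon^2
      + O(\epsilon^3).
  \]
  We can now describe a path of waves. Keeping the mean $Y_1$, we go linearly from
  $0$ to $(0, 0, w)$, and then follow $u_\epsilon$ up to a small
  $\epsilon_0 > 0$. Keeping $u_{\epsilon_0}$, we decrease $t$ from $1$ to $0$, and
  then slightly below $0$. The determinant stays positive throughout, and all
  functions involved factor through a torus, so these are waves. Finally we
  multiply the last unknown, mean included, by a positive constant varying
  continuously from $1$. This reaches every $Y_t$ with $t < 0$.
\end{proof}

\begin{thebibliography}{MAdP21}

\bibitem[BCO81]{BCO}
J.~M. Ball, J.~C. Currie and P.~J. Olver.
Null Lagrangians, weak continuity, and variational problems of arbitrary order.
\emph{J. Funct. Anal.} 41 (1981), 135--174.

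\bibitem[EM02]{EM}
Y.~Eliashberg and N.~Mishachev.
\emph{Introduction to the $h$-principle}.
Graduate Studies in Mathematics 48, American Mathematical Society, 2002.

\bibitem[For06]{Forstneric}
F.~Forstnerič.
Runge approximation on convex sets implies the Oka property.
\emph{Ann. of Math.} 163 (2006), 689--707.

\bibitem[Gro73]{Gromov73}
M.~Gromov.
Convex integration of differential relations.~I.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973), 329--343.

\bibitem[Gro86]{GromovPDR}
M.~Gromov.
\emph{Partial differential relations}. Springer, 1986.

\bibitem[MAdP21]{MAdP}
J.~Martínez-Aguinaga and Á.~del Pino.
Convex integration with avoidance and hyperbolic $(4,6)$ distributions.
arXiv:2112.14632.

\bibitem[MT21]{MT}
P.~Massot and M.~Theillière.
Holonomic approximation through convex integration.
arXiv:2107.04344.

\bibitem[Mor52]{Morrey}
C.~B. Morrey.
Quasi-convexity and the lower semicontinuity of multiple integrals.
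\emph{Pacific J. Math.} 2 (1952), 25--53.

\bibitem[Spr98]{Spring}
D.~Spring.
\emph{Convex integration theory}.
Monographs in Mathematics 92, Birkhäuser, 1998.

\bibitem[Šve92]{Sverak}
V.~Šverák.
Rank-one convexity does not imply quasiconvexity.
\emph{Proc. Roy. Soc. Edinburgh Sect.~A} 120 (1992), 185--189.

\bibitem[The22]{Theilliere}
M.~Theillière.
Convex integration theory without integration.
\emph{Math. Z.} 300 (2022), 2737--2770.

\end{thebibliography}

\end{document}
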